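\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Bochner--Riesz means and the Coulomb threshold]{Spectral multipliers for slowly decaying potentials: Bochner--Riesz means and the Coulomb threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35J10, 35P10, 42B08, 42B15, 81U05}

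\begin{document}

\begin{abstract}
We prove the Bochner--Riesz conjecture for $H=-\Delta+V$ on $\R^d$, $d\ge3$, when $V$ has a Coulomb tail and finitely many Coulomb singularities. This covers the hydrogen atom and one-electron molecules. We also obtain square function and maximal function bounds. Nothing is assumed about bound states or about zero energy. The free estimate, recently proved by OpenAI, is an input.

Coulomb decay is the threshold: if $V$ is smooth, radial and equal to $Z|x|^{-\mu}$ at infinity, $Z\ne0$, the conjecture holds if and only if $\mu\ge1$. For potentials subject only to $|V|\les\la x\ra^{-1-\sigma}$ we find the critical order for all $p$ and all $\sigma>0$. It equals the free one for every $p$ exactly when $\sigma\ge\frac{d-1}{2d}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $H=-\Delta+V$ on $\R^d$, $d\ge3$, with $V$ real. The Bochner--Riesz means of $H$ are
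$$
S^\delta_\lambda=(I-H/\lambda)_+^\delta,\qquad \lambda>0,\quad \delta\ge0.
$$
For $1\le p\le\infty$ put
$$
\alpha=\Big|\frac1p-\frac12\Big|,\qquad \delta(p)=\max\Big\{0,\ d\alpha-\frac12\Big\}.
$$
We say that the \emph{Bochner--Riesz conjecture holds for $H$} if $\sup_{\lambda\ge1}\|S_\lambda^\delta\|_{p\to p}<\infty$ for all $p$ and all $\delta>\delta(p)$. Our positive results concern the following potentials.

\begin{assumption}\label{assum}
$V=V_L+V_S$, both parts are real, and for some $\sigma>0$ and $X_1,\dots,X_n\in\R^d$,
$$
|\partial^\gamma V_L(x)|\le C_\gamma\la x\ra^{-1-|\gamma|}\ \text{ for all }\gamma,\qquad
|V_S(x)|\le C\sum_{j=1}^n|x-X_j|^{-1}\la x-X_j\ra^{-\sigma}.
$$
\end{assumption}

Define
$$
\delta_\sigma(p)=\max\Big\{\delta(p),\ \frac{(d-1)\alpha-\sigma}2\Big\}.
$$
Then $\delta_\sigma(p)=\delta(p)$ for all $p$ if and only if $\sigma\ge\frac{d-1}{2d}$.

\begin{theorem}[Section \ref{sec:BR}, Bochner--Riesz means]\label{thm:BR}
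Let $V$ satisfy Assumption \ref{assum}, and let $\lambda_0>0$, $1\le p\le\infty$, $\delta>\delta_\sigma(p)$. Then
\begin{equation}\label{unif}
\sup_{\lambda\ge\lambda_0}\|S_\lambda^\delta\|_{p\to p}<\infty,
\end{equation}
and for $p\ge2$
$$
\Big\|\sup_{\lambda\ge\lambda_0}|S^\delta_\lambda f|\Big\|_p\les\|f\|_p.
$$
As $\lambda\to\infty$, $S_\lambda^\delta f\to f$ in $L^p$ if $p<\infty$, and almost everywhere if $2\le p<\infty$.

Conversely, if $p\neq2$ and \eqref{unif} holds for some $\delta\ge0$, then $\delta>\delta(p)$.
\end{theorem}

\begin{corollary}\label{cor}
Let $H=-\Delta+\sum_{j=1}^nZ_j|x-X_j|^{-1}$ with $Z_j\in\R$, and let $p\ne2$. Then \eqref{unif} holds if and only if $\delta>\delta(p)$. In particular, the eigenfunction expansion of the hydrogen atom is Bochner--Riesz summable of every positive order in $L^p(\R^3)$ for $3/2\le p\le3$.
\end{corollary}

Theorem \ref{thm:BR} follows from the analogue for $H$ of Stein's square function estimate at a single dyadic scale.

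\begin{theorem}[Section \ref{sec:square}, square function bounds]\label{thm:square}
Let $V$ satisfy Assumption \ref{assum}, and let $\chi\in C_c^\infty(0,\infty)$ be real, $k_0>0$, $2\le p\le\infty$ and $s>\delta_\sigma(p)+\frac12$. Put
$$
\mathcal G_kf=\Big(\int_\R\la t\ra^{-2s}\big|e^{-itH/k^2}\chi(H/k^2)f\big|^2dt\Big)^{1/2}.
$$
Then $\|\mathcal G_kf\|_p\les\|f\|_p$, uniformly for $k\ge k_0$. Consequently $\|m(H/k^2)\|_{p\to p}\les\|m\|_{H^s}$ whenever $\supp m\subset[\frac12,2]$.
\end{theorem}

Both decay rates in Assumption \ref{assum} are optimal.

\begin{theorem}[Section \ref{sec:rough}, short-range potentials]\label{thm:rough}
For $0<\sigma<\frac{d-1}{2d}$ there is a smooth real $V$ with $|V|\le\la x\ra^{-1-\sigma}$ such that, for all $p$ and $\lambda_0$, \eqref{unif} implies $\delta\ge\delta_\sigma(p)$.
\end{theorem}

\begin{theorem}[Section \ref{sec:long}, long-range potentials]\label{thm:long}
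Let $V$ be smooth, real and radial, with $V=Z|x|^{-\mu}$ outside a ball, $Z\ne0$. If $0<\mu<1$, then \eqref{unif} implies
$$
\delta\ge\frac{(1-\mu)(d-1)}2\,\alpha.
$$
Hence, for $\mu>0$, the Bochner--Riesz conjecture holds for $H$ if and only if $\mu\ge1$.
\end{theorem}

\subsection{The class of potentials}
The long-range part $V_L$ may be large and non-radial, and $V_S$ needs no regularity. For Corollary \ref{cor} take $V_L=(\sum_jZ_j)\la x\ra^{-1}$ and $\sigma=1$. In $\R^3$, Theorems \ref{thm:BR} and \ref{thm:rough} say that the conjecture holds for all potentials with $|V|\les\la x\ra^{-\mu}$ if and only if $\mu\ge4/3$. By comparison, $\la x\ra^{-\mu}$ belongs to the global Kato class only for $\mu>2$.

\subsection{Spectral properties of the Hamiltonian. Bound states}
Under Assumption \ref{assum}, $H$ is self-adjoint on $H^2$, is bounded below, and has no positive eigenvalues. It may have infinitely many negative eigenvalues, as hydrogen does, and zero may be an eigenvalue or a resonance. We never project away the bound states. The multiplier $(1-E/\lambda)_+^\delta$ is smooth near $E\le0$, and heat kernel bounds control that part. The only spectral information we need is local energy decay at positive energies (Appendix \ref{app}).

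\subsection{Spectral multipliers in the free case}
Let
$$
p_c=\frac{2d}{d-1},\qquad p_s=\frac{2(d+1)}{d-1}.
$$
For $V=0$ and $p\ne2$, the condition $\delta>\delta(p)$ is necessary by Herz \cite{Herz} and Fefferman \cite{Fef71}. For $p\ge p_s$ its sufficiency follows from the Stein--Tomas theorem by the argument of \cite{Fef73}. The full range follows from Sogge's local smoothing conjecture, which is proved in the 2026 preprints \cite{OAI3} for $d=3$ and \cite{OAI} for all $d$. We use this result in the following form, obtained from \cite[Theorem 1.2]{Wang} by rescaling and summing over dyadic time intervals.

\begin{theorem}[OpenAI]\label{thm:LS}
For $\phi\in C_c^\infty(\R^d\setminus\{0\})$, $T\ge2$ and $\epsilon>0$,
$$
\|e^{-it\sqrt{-\Delta}}\phi(D)f\|_{L^{p_c}(\R^d\times[-T,T])}\les_\epsilon T^{1/p_c+\epsilon}\|f\|_{p_c}.
$$
\end{theorem}

It enters only through Lemma \ref{free}. The transfer from $-\Delta$ to $H$ and the lower bounds do not depend on it.

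\subsection{Discussion of the results}
Beceanu and Goldberg \cite{BG} treat potentials in the closure of the test functions in the global Kato class of $\R^3$, without zero or positive energy bound states. They bound the means on the continuous subspace for $\alpha<\delta/2$. The sharp order in the Stein--Tomas range is known for several classes of Schr\"odinger operators through restriction estimates; see \cite{GHS, COSY, SYY}. On closed manifolds this method gives the order $\max\{\delta(p),\frac{d-1}2\alpha\}$ \cite{Sog}, which cannot be improved in general \cite{Zha}. Our order $\delta_\sigma(p)$ moves from that value to the Euclidean one as $\sigma$ increases.

For rapidly decaying potentials all free multiplier bounds transfer to $H$, because the wave operators are bounded on $L^p$ \cite{Yaj, BS}. For Coulomb potentials the usual wave operators do not exist. Hoshiya and Taira \cite{HT} show, in dimension one, that modified wave operators can be unbounded on $L^p$ for $p\ne2$. We know of no earlier sharp Bochner--Riesz bound for a Coulomb potential outside the Stein--Tomas range and its dual.

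Both thresholds have one explanation. A potential at distance $r$ from the origin can turn part of a converging wave into a parallel beam of width $r$ and length $r^2$, which increases the $L^p$ norm for $p>2$. An oscillating potential of size $r^{-1-\sigma}$ does so with amplitude $r^{-\sigma}$. The potential $|x|^{-\mu}$ acts as a lens of focal length $r^{1+\mu}$, and this is shorter than $r^2$ exactly when $\mu<1$.

In the positive direction, we remove $V_L$ from incoming and from outgoing waves by the phases of Isozaki and Kitada \cite{IK}. The mismatch between the two phases is a function of momentum and angular momentum, familiar from the long-range scattering matrix \cite{Yaf}. The key step is to quantize it as an average of rotations and Fourier multipliers, in the manner of the Weyl calculus of \cite{And}. The resulting operator commutes with $-\Delta$ and is bounded on $L^p$ up to logarithms. All remaining errors are short-range and can be estimated through $L^2$, as in \cite{Fef73}. The passage from square functions to maximal functions is classical; see \cite{Car, LRS}.

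We do not determine the critical order for $\mu<1$, where Theorem \ref{thm:long} is only a lower bound. We also leave open the endpoint $\delta=\delta_\sigma(p)>\delta(p)$. Since Assumption \ref{assum} is pointwise, it does not contain the whole class of \cite{BG}.

\section{Notations and preliminary remarks}

\noindent Notations:
\begin{itemize}
\item $T\ge2$ is a large parameter, and $A\lea B$ means $A\le C_\epsilon T^\epsilon B$ for every $\epsilon>0$.
\item $H_0=-\Delta$, $R_0(z)=(H_0-z)^{-1}$ and $R(z)=(H-z)^{-1}$.
\item On any Euclidean space, $\theta$ is a smooth cutoff equal to $1$ on the unit ball and supported in the ball of radius $2$. Also $(\beta_r)_{r=1,2,4,\dots}$ is a smooth dyadic partition of unity, with $\beta_r$ supported where $\la\cdot\ra\sim r$.
\item $L^p$ bounds are proved on $L^2\cap L^p$, and $N$ is arbitrarily large.
\end{itemize}

We may assume $\sigma\le\frac12$, since this does not change $\delta_\sigma$. A dilation conjugates $H/k^2$ to $H_k=-\Delta+k^{-2}V(x/k)$ and preserves operator norms on $L^p$. Put $Y_0=0$ and $Y_j=kX_j$. The rescaled potential, again called $V$, splits as $V_L+V_1+\dots+V_n$ with
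\begin{equation}\label{resc}
|\partial^\gamma V_L|\les k^{-1}(k+|x|)^{-1-|\gamma|},\qquad |V_j|\les k^{-1/2}|x-Y_j|^{-1}\la x-Y_j\ra^{-\sigma}.
\end{equation}
In this section, Section \ref{sec:square} and Appendix \ref{app} we write $H$ for $H_k$. All constants are uniform in $k\ge k_0$.

\begin{lemma}\label{kernel}
If $m$ is supported in a fixed compact set and $|m^{(j)}|\les T^j$ for all $j$, then
$$|m(H)(x,y)|\les T\la(x-y)/T\ra^{-N}.$$
The same holds for any fixed bounded real potential.
\end{lemma}
\begin{proof}
The potentials lie uniformly in the local Kato class. Hence $H\ge-c$ and $e^{-H}(x,y)\les e^{-|x-y|^2/8}$; see \cite{Sim}. Write $m(H)=e^{-H}F(\sqrt{H+c})e^{-H}$, where $F(s)=e^{2(s^2-c)}m(s^2-c)$ is even and $|\widehat F(t)|\les\la t/T\ra^{-N-1}$. Finite speed of propagation for $\cos(t\sqrt{H+c})$ gives
$$\|1_AF(\sqrt{H+c})1_B\|_{2\to2}\les T\la\operatorname{dist}(A,B)/T\ra^{-N}.$$
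Pairing with $e^{-H}(x,\cdot)$ and $e^{-H}(\cdot,y)$ finishes the proof.
\end{proof}

Fix a real $\chi\in C_c^\infty(0,\infty)$ and a compact interval $\Lambda\subset(0,\infty)$ containing $\supp\chi$ in its interior. Write $z=\lambda+i/T$ and $\X=L^p_x(\R^d;L^2_\lambda(\Lambda))$. By Plancherel's theorem in $t$,
$$
G_Tf:=\Big(\int_0^\infty e^{-2t/T}|e^{-itH}\chi(H)f|^2dt\Big)^{1/2}=\Big(\frac1{2\pi}\int_\R|R(z)\chi(H)f|^2d\lambda\Big)^{1/2}.
$$
By Lemma \ref{kernel}, the range $\lambda\notin\Lambda$ contributes at most $C\la x\ra^{-N}*|f|$.

\begin{lemma}\label{local}
Let $2\le q\le p\le\infty$. Then $\|G_Tf\|_p\les\|G_Tf\|_q$. Moreover, if $a\ge0$ and $\|G_Tf\|_p\lea T^a\|f\|_p+T^b\|f\|_q$ for all $f$, then
$$\|G_Tf\|_p\lea\big(T^a+T^{b+d(1/q-1/p)}\big)\|f\|_p.$$
\end{lemma}
\begin{proof}
Write $\chi=\tilde\chi\chi$ with $\tilde\chi\in C_c^\infty$. Lemma \ref{kernel} gives $G_Tf\les\la x\ra^{-N}*G_Tf$, which implies the first claim. It also bounds the kernel of $R(z)\chi(H)$ by $CT^2\la\lambda\ra^{-1}\la(x-y)/T\ra^{-N}$, so the region $|x-y|\ge T^{1+\epsilon}$ contributes $O(\|f\|_p)$. Tile $\R^d$ by cubes $Q$ of side $T^{1+\epsilon}$, apply the hypothesis and H\"older's inequality to $1_{3Q}f$, and sum in $\ell^p$.
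\end{proof}

\begin{lemma}\label{free}
For $2\le p\le\infty$, $\|R_0(z)f\|_\X\lea T^{1/2+\delta(p)}\|f\|_p$.
\end{lemma}
\begin{proof}
If $\chi_0\in C_c^\infty(0,\infty)$ equals $1$ near $\Lambda$, the kernels of $R_0(z)(1-\chi_0(H_0))$, $\lambda\in\Lambda$, have a common integrable majorant. So it suffices to bound the function $G_Tf$ formed with $H_0$ and $\chi_0$.

By duality in $t$, $G_Tf(x)$ is the supremum of $|m(|D|)f(x)|$ over the functions
$$
m(\kappa)=1_{\kappa>0}\,\chi_0(\kappa^2)\int_0^\infty h(t)e^{-t/T}e^{-it\kappa^2}dt,\qquad\|h\|_2=1.
$$
These satisfy $\|m^{(j)}\|_2\les T^j$. Fourier inversion and Cauchy--Schwarz therefore give, for a suitable $\phi$,
$$
G_Tf\les\Big(\int_\R\la t/T\ra^{-N}|e^{-it|D|}\phi(D)f|^2dt\Big)^{1/2}.
$$
Theorem \ref{thm:LS} and H\"older's inequality in $t$ prove the claim at $p=p_c$. Interpolation with $p=2$ covers $p<p_c$, and Lemma \ref{local} with $q=p_c$ covers $p>p_c$.
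\end{proof}

Let $\Sigma^m$ be the class of $T$-dependent symbols, supported in a fixed compact set of $\xi\neq0$, such that
$$
|\partial_x^\gamma\partial_\xi^{\gamma'}a(x,\xi)|\lea\la x\ra^{m-|\gamma|}\quad\text{for all }\gamma,\gamma'.
$$
Put $\Op(a)f=(2\pi)^{-d}\int e^{ix\cdot\xi}a(x,\xi)\widehat f(\xi)\,d\xi$. For $a\in\Sigma^m$ and $b\in\Sigma^{m'}$, the standard calculus gives
\begin{equation}\label{comp}
\Op(a)\Op(b)-\Op(ab)\in\Op(\Sigma^{m+m'-1}).
\end{equation}
We say that an operator has \emph{order} $m$ if its kernel is $\lea\la x\ra^m\la x-y\ra^{-d-2}$. This holds for $\Op(a)$ as soon as $a$ has compact support in $\xi$ and $|\partial_\xi^\gamma a|\lea\la x\ra^m$ for $|\gamma|\le d+2$.

Operators of order $0$ have norm $\lea1$ on $L^p$, on $\X$, and on $L^2$ with any weight $\la x-Y\ra^s$, $|s|\le1$. By Young's inequality, for $p\ge2$,
\begin{equation}\label{orders}
\|Ku\|_p\lea\|\la x\ra^{-1}u\|_2\ \text{ if $K$ has order }-1,\qquad
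\|\la x\ra Ku\|_2\lea\|\la x\ra^{-3/4}u\|_2\ \text{ if $K$ has order }-\tfrac74.
\end{equation}

\section{Square function bounds}\label{sec:square}

Theorem \ref{thm:square} follows from the next statement.

\begin{proposition}\label{main}
For $2\le p\le\infty$, $\|G_Tf\|_p\lea T^{1/2+\delta_\sigma(p)}\|f\|_p$.
\end{proposition}

We have $\delta_\sigma(p)=\delta(p)=d\alpha-\frac12$ for $p\ge p_s$. By Lemma \ref{local} we may therefore assume $2\le p\le p_s$, so that $H^2\subset L^p$. Put
$$
P=T^{1/2-d\alpha+\delta_\sigma(p)}\ge1.
$$
Fix radial $\zeta_1,\zeta_2,\zeta_3\in C_c^\infty(\R^d\setminus\{0\})$ such that $\zeta_1=1$ near $\{|\xi|^2\in\Lambda\}$ and $\zeta_{j+1}=1$ on $\supp\zeta_j$.

\subsection{Short-range errors}

\begin{lemma}\label{far}
For $\lambda\in\Lambda$, $Y\in\R^d$ and $0<\epsilon<\sigma/2$,
$$
\|R_0(z)h\|_p\les_\epsilon T^\epsilon P\,\|\la x-Y\ra^{1/2+\sigma-\epsilon}h\|_2.
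$$
\end{lemma}
\begin{proof}
The operator $R_0(z)(1-\zeta_1(D))$ maps $L^2$ to $H^2$ uniformly. Write the rest as $\sum_MQ_M$, with $M\ge1$ dyadic and
$$
Q_M=i\int_0^\infty\beta_M(t)e^{itz}e^{-itH_0}\zeta_1(D)\,dt.
$$
Omit a common factor $e^{-cM/T}$ from the bounds that follow. The symbol of $Q_M$ is $O(M\la M(|\xi|^2-\lambda)\ra^{-N})$. Its kernel is $O(M^{-(d-1)/2})$: for $|x|\ll M$ use non-stationary phase, and otherwise use polar coordinates and the decay of the Fourier transform of surface measure.

Let $h$ be supported in $B(Y,\rho)$, $\rho\ge1$, with $\|h\|_2=1$. By the trace inequality \cite{AH}, $\widehat h$ has $L^2$ norm $O(\rho^{1/2})$ on each sphere of radius $\sim1$. Plancherel's theorem, the Stein--Tomas theorem and the kernel bound give, respectively,
$$
\|Q_Mh\|_2\les(M\rho)^{1/2},\qquad\|Q_Mh\|_{p_s}\les\rho^{1/2},\qquad\|Q_Mh\|_\infty\les M^{-(d-1)/2}\rho^{d/2}.
$$
Interpolating the first bound with each of the other two, we get
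$$
\|Q_Mh\|_p\les\rho^{1/2}M^{1/2-d\alpha}\min(\rho,M^{1/2})^{(d-1)\alpha}.
$$
Now $\rho^{-\sigma+2\epsilon}\min(\rho,M^{1/2})^{(d-1)\alpha}\le M^{\delta_\sigma(p)+\epsilon}$, and $\frac12-d\alpha+\delta_\sigma(p)+\epsilon>0$. Restoring $e^{-cM/T}$ and summing in $M$ gives the bound $\rho^{1/2+\sigma-2\epsilon}T^\epsilon P$. Finally, decompose a general $h$ into dyadic shells centered at $Y$.
\end{proof}

\subsection{The scattering phase}
Let $W=V_L\,\theta(x/T^2)$ and
$$
\Phi_+=\int_0^\infty W(x+2t\xi)\,dt,\qquad\Phi_-=-\int_{-\infty}^0W(x+2t\xi)\,dt,\qquad\tau=\frac{x\cdot\xi}{\la x\ra|\xi|}.
$$
Both phases solve
\begin{equation}\label{transport}
2\xi\cdot\nabla_x\Phi_\pm=-W.
\end{equation}
If $\pm\tau\ge-\frac34$, $|\xi|\sim1$ and $t\ge0$, then $\la x\pm2t\xi\ra\sim\la x\ra+t$. In that region, differentiation under the integral sign gives
$$
|\partial_x^\gamma\partial_\xi^{\gamma'}\Phi_\pm|\les\la x\ra^{-|\gamma|}\log T.
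$$
So multiplication by $e^{i\Phi_\pm}$ or $e^{-i\Phi_\pm}$ preserves the symbols in $\Sigma^m$ that are supported there.

The difference $\Theta=\Phi_+-\Phi_-$ depends only on $\xi$ and on the component $x_\perp$ of $x$ orthogonal to $\xi$. It obeys the same bounds only away from $\tau=\pm1$, so it needs a different quantization.

\begin{lemma}\label{rot}
There is an operator $S$ with the following properties.
\begin{enumerate}
\item[(a)] $S$ commutes with $H_0$ and has norm $\lea1$ on $L^p$ and on $\X$.
\item[(b)] If $q\in\Sigma^{-1}$ is supported where $|\tau|\le\frac34$ and $\xi\in\supp\zeta_2$, then
$$\big\|\la x\ra\big(S\Op(q)-\Op(e^{-i\Theta}q)\big)u\big\|_2\lea\|\la x\ra^{-3/4}u\|_2.$$
\item[(c)] If $a,c\in\Sigma^0$ are supported in disjoint ranges of $\tau$, then $\|\Op(c)S\Op(a)u\|_p\lea\|\la x\ra^{-1}u\|_2$.
\end{enumerate}
The same holds with $-\Theta$ in place of $\Theta$.
\end{lemma}

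\begin{proof}
On antisymmetric matrices use the inner product $\la\Omega,L\ra=\frac12\operatorname{tr}(\Omega^{\mathsf T}L)$. The angular momentum $L(x,\xi)=\xi x^{\mathsf T}-x\xi^{\mathsf T}$ satisfies
$$
\la\Omega,L(x,\xi)\ra=\Omega x\cdot\xi,\qquad x_\perp=-L(x,\xi)\xi/|\xi|^2,\qquad|L(x,\xi)|=|\xi||x_\perp|.
$$
For an arbitrary antisymmetric $L$ put $b=-L\xi/|\xi|^2$, which is orthogonal to $\xi$. For dyadic $r\ge1$ and a large constant $C$, define
$$
m_r(L,\xi)=\Big(\exp\Big(-i\int_\R W(b+2t\xi)\,dt\Big)-1\Big)\,\beta_r(b)\,\theta\Big(\frac L{Cr}\Big)\,\zeta_3(\xi).
$$
Only the $O(\log T)$ values $r\les T^2$ contribute, and
\begin{equation}\label{summ}
1+\sum_rm_r(L(x,\xi),\xi)=e^{-i\Theta(x,\xi)}\quad\text{for }\xi\in\supp\zeta_2.
\end{equation}
On the support of $m_r$ we have $|L|\les r$ and $\la b+2t\xi\ra\sim r+|t|$. Hence $|\partial_L^\gamma\partial_\xi^{\gamma'}m_r|\lea r^{-|\gamma|}$. Fourier inversion in $L/r$ gives
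$$
m_r(L,\xi)=\int e^{i\la\Omega,L\ra/r}n_r(\Omega,\xi)\,d\Omega,\qquad|\partial_\Omega^\gamma\partial_\xi^{\gamma'}n_r|\lea\la\Omega\ra^{-N}.
$$

Write $O=\exp(\Omega/r)\in SO(d)$ and $U_Of(x)=f(Ox)$. Choose $c_0>0$ so that $\exp$ is a diffeomorphism on the ball of radius $3c_0$. Set
$$
S=I+\sum_rS_r,\qquad S_r=\int\theta\Big(\frac\Omega{c_0r}\Big)\,U_O\,n_r(\Omega,D)\,d\Omega.
$$
The multiplier $n_r(\Omega,D)$ has a kernel of $L^1$ norm $\lea\la\Omega\ra^{-N}$, and $U_O$ is an isometry commuting with $H_0$. This proves (a).

For (c), note that $\Op(c)U_O=U_O\Op(c^O)$, where $c^O(x,\xi)=c(O^{-1}x,O^{-1}\xi)$. Since $\tau$ is rotation invariant, $c^Oa=0$. By \eqref{comp}, $\Op(c^O)n_r(\Omega,D)\Op(a)$ has order $-1$, with constant $\lea\la\Omega\ra^{-N}$. The operator $\Op(c)\Op(a)$ also has order $-1$. Now apply \eqref{orders}.

For (b), formula \eqref{comp} shows that $n_r(\Omega,D)\Op(q)-\Op(n_r(\Omega,\cdot)q)$ has order $-2$, again with constant $\lea\la\Omega\ra^{-N}$. Its contribution is acceptable because $U_O$ commutes with $\la x\ra$. What remains of $S_r\Op(q)$ is exactly $\Op(q_r)$, where
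$$
q_r(x,\xi)=\int\theta\Big(\frac\Omega{c_0r}\Big)e^{i(Ox-x)\cdot\xi}\,n_r(\Omega,\xi)\,q(Ox,\xi)\,d\Omega.
$$
Let $\rho=\la x\ra$. By \eqref{summ} and \eqref{orders}, it suffices to prove
\begin{equation}\label{goal}
\big|\partial_\xi^\gamma\big(q_r-m_r(L(x,\xi),\xi)\,q\big)\big|\lea\rho^{-7/4},\qquad|\gamma|\le d+2.
\end{equation}
This is trivial for bounded $\rho$, so let $\rho$ be large. Put $\kappa=\frac1{4(d+4)}$.

Suppose first that $r\ge\rho^{1-\kappa}$. Then $Ox-x=\Omega x/r+O(|\Omega|^2\rho^{-1+2\kappa})$. Also, $q(Ox,\xi)-q(x,\xi)$ and its $\xi$-derivatives are $\lea|\Omega|\rho^{-2+\kappa}$. Removing the cutoff in $\Omega$ produces an error $\lea r^{-N}$. After these three replacements the integral is $m_r(L(x,\xi),\xi)q(x,\xi)$. Each $\xi$-derivative of the exponential costs at most $C\la\Omega\ra^2\rho^\kappa$. So the left side of \eqref{goal} is $\lea\rho^{-2+(|\gamma|+2)\kappa}\le\rho^{-7/4}$.

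Suppose now that $r<\rho^{1-\kappa}$. Since $\la x_\perp\ra^2=(1-\tau^2)\la x\ra^2$, we have $|x_\perp|\sim\rho$ on $\supp q$. Thus $m_rq=0$. The phase $Ox\cdot\xi$ in $q_r$ has differential $\la dO\,O^{-1},L(Ox,\xi)\ra$. On the support of the integrand, its gradient in $\Omega$ therefore has size $\sim\rho/r\ge\rho^\kappa$, and its higher derivatives are $O(\rho/r)$. Repeated integration by parts gives $|\partial_\xi^\gamma q_r|\lea\rho^{-N}$. This proves \eqref{goal}.

For $-\Theta$, replace $W$ by $-W$ in the definition of $m_r$.
\end{proof}

\subsection{Proof of Proposition \ref{main} and Theorem \ref{thm:square}}
Let $g=\chi(H)f$ and $u=R(z)g$. Lemma \ref{kernel} gives $\|g\|_p\les\|f\|_p$. By Lemma \ref{local} with $q=2$, it is enough to show that
\begin{equation}\label{target}
\|u\|_\X\lea A:=T^{1/2+\delta(p)}\|f\|_p+P\|f\|_2.
\end{equation}
Let $\|\cdot\|$ denote the norm of $L^2(\Lambda\times\R^d)$. Proposition \ref{LE}, Hardy's inequality and \eqref{resc} give, for every $\epsilon>0$,
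\begin{equation}\label{apriori}
\|\la x\ra^{-3/4}u\|+\sum_{j=1}^n\|\la x-Y_j\ra^{1/2+\sigma-\epsilon}V_ju\|\les_\epsilon\|f\|_2.
\end{equation}
The spectral theorem gives $\|u\|\les T^{1/2}\|f\|_2$. Since $p\ge2$, the $\X$ norm is at most the $L^2_\lambda L^p_x$ norm. So we may use $L^2\to L^p$ estimates for each $\lambda$ separately.

\smallskip
\emph{Step 1: splitting $u$.} We have $(1-\zeta_1(D))u=(1-\zeta_1(D))R_0(z)(g-Vu)$. By \eqref{apriori}, its $\X$ norm is $O(\|f\|_2)$.

Choose a smooth $\eta_1$, supported in $[-\frac14,\infty)$, with $\eta_1(\tau)+\eta_1(-\tau)=1$. Put $c_\pm=\zeta_1(\xi)\eta_1(\pm\tau)$. It remains to bound $\Op(c_+)u$ and $\Op(c_-)u$. We begin with the first.

\smallskip
\emph{Step 2: an equation without the long-range part.} Choose a smooth $\eta$ with $\eta=0$ on $(-\infty,-\frac34]$ and $\eta=1$ on $[-\frac12,\infty)$. Put
$$
a_+=e^{-i\Phi_+}\eta(\tau)\zeta_2,\qquad a_-=e^{-i\Phi_-}(1-\eta(\tau))\zeta_2,\qquad q=-2i\zeta_2\,\xi\cdot\nabla_x\big(\eta(\tau)\big).
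$$
Then $a_\pm\in\Sigma^0$. The symbols $e^{-i\Phi_\pm}q$ belong to $\Sigma^{-1}$ and are supported where $|\tau|\le\frac34$.

We have the exact identity $[H_0,\Op(a)]=\Op(-2i\xi\cdot\nabla_xa-\Delta_xa)$. Together with \eqref{transport} and $(H_0-z)u=g-Vu$, it gives
$$
(H_0-z)\Op(a_\pm)u=\Op(a_\pm)g\pm\Op(e^{-i\Phi_\pm}q)u+h_\pm,
$$
where
$$
h_\pm=\big([W,\Op(a_\pm)]-\Op(\Delta_xa_\pm)\big)u-\sum_{j=1}^n\Op(a_\pm)V_ju-\Op(a_\pm)(V_L-W)u.
$$
The operator in the first term of $h_\pm$ has order $-2$. Thus \eqref{orders}, \eqref{apriori} and Lemma \ref{far} with $Y=0$ apply to that term; recall that $\frac12+\sigma\le1$. For the terms containing $V_j$, use \eqref{apriori} and Lemma \ref{far} with $Y=Y_j$. For the last term, use $|V_L-W|\les T^{-2}$ and $\|R_0(z)\|_{2\to p}\les T$. Altogether,
\begin{equation}\label{herr}
\|R_0(z)h_\pm\|_\X\lea P\|f\|_2.
\end{equation}

Now let $v=\Op(a_+)u+S\Op(a_-)u$. Since $S$ commutes with $H_0$,
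\begin{align*}
v={}&R_0(z)\big(\Op(a_+)+S\Op(a_-)\big)g+R_0(z)\big(\Op(e^{-i\Phi_+}q)-S\Op(e^{-i\Phi_-}q)\big)u\\
&+R_0(z)h_++SR_0(z)h_-.
\end{align*}
In the first term, $R_0(z)$ acts on a function that is independent of $\lambda$ and has $L^p$ norm $\lea\|f\|_p$. So Lemma \ref{free} applies. In the second term, $e^{-i\Theta}e^{-i\Phi_-}=e^{-i\Phi_+}$. Lemma \ref{rot}(b), \eqref{apriori} and Lemma \ref{far} then show that its $\X$ norm is $\lea P\|f\|_2$. With \eqref{herr} and Lemma \ref{rot}(a), we conclude that $\|v\|_\X\lea A$.

\smallskip
\emph{Step 3: recovering $u$.} The symbol $c=e^{i\Phi_+}c_+\in\Sigma^0$ satisfies $ca_+=c_+$. It is supported where $\tau\ge-\frac14$, while $a_-$ is supported where $\tau\le-\frac12$. By \eqref{comp}, \eqref{orders} and Lemma \ref{rot}(c),
$$
\|\Op(c)v-\Op(c_+)u\|_\X\lea\|\la x\ra^{-1}u\|\les\|f\|_2.
$$
Hence $\|\Op(c_+)u\|_\X\lea A$.

For $\Op(c_-)u$, repeat Steps 2 and 3 with $\tau$ replaced by $-\tau$, with $\Phi_+$ and $\Phi_-$ exchanged, and with $\Theta$ replaced by $-\Theta$. This proves \eqref{target} and Proposition \ref{main}.

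\smallskip
Since $V$ and $\chi$ are real, in the rescaled variables
$$\mathcal G_kf\les\sum_{T\text{ dyadic}}T^{-s}\big(G_Tf+G_T\bar f\big).$$
The series converges in $L^p$ for $s>\frac12+\delta_\sigma(p)$. If $\chi=1$ on $\supp m$, Fourier inversion and Cauchy--Schwarz give
\begin{equation}\label{pointwise}
|m(H/k^2)f|\les\|m\|_{H^s}\,\mathcal G_kf
\end{equation}
in the original variables. This proves Theorem \ref{thm:square}. \qed

\section{Bochner--Riesz means}\label{sec:BR}

Here and in Section \ref{sec:lower}, $H$ is again the unscaled operator.

\begin{proof}[Proof of Theorem \ref{thm:BR}]
Let $p\ge2$ and choose $s$ with $\delta_\sigma(p)+\frac12<s<\delta+\frac12$. Take $\chi=1$ on $[\frac12,2]$. Write $\lambda=k^2\lambda'$, where $\lambda'\in[1,2)$ and $k^2\in\{\lambda_0,2\lambda_0,4\lambda_0,\dots\}$.

The operators $H/k^2$ are uniformly bounded below. On their spectra we can therefore split $(1-E/\lambda')_+^\delta=m_0(E)+m_1(E)$, where $m_0$ ranges over a bounded subset of $C_c^\infty(\R)$, and $m_1$ is supported in $[\frac12,2]$ and bounded in $H^s$. Lemma \ref{kernel} and \eqref{pointwise} give
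$$
\sup_{\lambda\ge\lambda_0}|S_\lambda^\delta f|\les\mathcal Mf+\sup_k\mathcal G_kf_k,\qquad f_k=\tilde\chi(H/k^2)f.
$$
Here $\mathcal M$ is the Hardy--Littlewood maximal operator, and $\tilde\chi\in C_c^\infty(0,\infty)$ equals $1$ on $\supp\chi$.

The map $f\mapsto(f_k)$ is bounded from $L^p$ to $\ell^p(L^p)$. This follows from the spectral theorem for $p=2$, from Lemma \ref{kernel} for $p=\infty$, and from interpolation in between. Theorem \ref{thm:square} now gives the maximal inequality. Duality gives \eqref{unif} for $p<2$.

For convergence, let $h\in C_c^\infty$. As $j\to\infty$, the functions $f=\theta(H/j)h$ tend to $h$ in $L^2$, and by Lemma \ref{kernel} they are uniformly $O(\la x\ra^{-N})$. Such functions are therefore dense in $L^p$ for $p<\infty$. For each of them, $S_\lambda^\delta f-f=m_\lambda(H)h$ with $m_\lambda\to0$ in $C_c^\infty(\R)$. So $S^\delta_\lambda f\to f$ uniformly and in $L^p$. Both convergence statements follow by density.

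For the converse we use transplantation, as in \cite{KST}. By \eqref{resc}, $H_kh\to H_0h$ in $L^2$ as $k\to\infty$, for $h\in C_c^\infty$. Thus $H_k\to H_0$ in the strong resolvent sense, and $(I-H_k)_+^\delta\to(I-H_0)_+^\delta$ strongly. If \eqref{unif} holds, the limit is bounded on $L^p$. For $p\ne2$ this forces $\delta>\delta(p)$ by \cite{Herz, Fef71}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

By duality we may take $p\ge2$.

\begin{lemma}\label{bump}
Let $V$ be bounded and real, assume \eqref{unif}, and fix $k$ with $k^2\ge4\lambda_0$. If $\supp m\subset[\frac12,2]$ and $\|m^{(j)}\|_1\les T^{j-1}$ for $j\ge1$, then $\|m(H/k^2)\|_{p\to p}\les T^\delta$. Moreover, $\|R(k^2+i/T)\|_{p\to p}\les T^{1+\delta}$.
\end{lemma}
\begin{proof}
Rescale so that $k=1$, and let $j$ be the integer with $\delta<j\le\delta+1$. Taylor's formula and the beta integral give $m(E)=\int(\lambda-E)_+^\delta m_\delta(\lambda)\,d\lambda$, where
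$$
m_\delta(\lambda)=c_\delta\int_0^\infty t^{j-\delta-1}m^{(j+1)}(\lambda+t)\,dt.
$$
Split this integral at $t=1/T$ and integrate by parts once on $t>1/T$. This gives $\|m_\delta\|_1\les T^\delta$.

Let $\chi\in C_c^\infty(\frac14,4)$ equal $1$ on $\supp m$. Then $m(H)=\chi(H)\int_{1/4}^2\lambda^\delta m_\delta(\lambda)S_\lambda^\delta\,d\lambda$, and $\chi(H)$ is bounded on $L^p$. This proves the first claim.

Apply it to $T^{-1}(E-1-i/T)^{-1}$, cut off smoothly near $E=1$. The rest of the resolvent is uniformly bounded on $L^p$, by a dyadic decomposition in energy and Lemma \ref{kernel}.
\end{proof}

\subsection{Short-range potentials}\label{sec:rough}

\begin{proof}[Proof of Theorem \ref{thm:rough}]
We use the norms
$$\|h\|_B=\sum_rr^{1/2}\|\beta_rh\|_2,\qquad\|u\|_{B^*}=\sup_rr^{-1/2}\|\beta_ru\|_2.$$
By \cite{AH} and scaling, $\|R_0(k^2+i/T)\|_{B\to B^*}\les1$ uniformly for $k\ge1$.

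Let $J_\kappa(x)=|\kappa|^{(d-1)/2}\int_{S^{d-1}}e^{i\kappa x\cdot\omega}d\omega$. This function is real for real $\kappa$. It is $O(|x|^{-(d-1)/2})$ when $|x||\im\kappa|\les1$.

Choose positive integers $k_j$ that take each value infinitely often. Choose radii with $r_1$ large and $r_{j+1}\ge e^{r_j}$, and a nonzero smooth $\beta\ge0$ supported in $1<|x|<2$. For a small $c>0$, put
$$
V=c\sum_jr_j^{(d-3)/2-\sigma}\beta(x/r_j)\,J_{k_j}(x)\cos(k_jx_1).
$$
Then $|V|\les c\la x\ra^{-1-\sigma}$ and $\|V\|_{B^*\to B}\les c$. A Neumann series gives $\|R(k^2+i/T)\|_{B\to B^*}\les1$.

Assume \eqref{unif} and fix an integer $k\ge2\sqrt{\lambda_0}$. Let $r=r_j\to\infty$ along the indices with $k_j=k$. Put $T=r^2$, $z=k^2+i/T$, write $x=(x_1,x')$, and set
$$
u_1=\theta(x/T)J_{\sqrt z},\qquad u_2=e^{ikx_1}\theta(x_1/T)\,\theta(x'/2r),\qquad f=(H_0-z)u_1,\qquad h=(H_0-\bar z)u_2.
$$
The function $f$ is $O_k(T^{-(d+1)/2})$ and is supported where $|x|\sim T$. The function $h$ is $O_k(1/T)$, and $h$ and $u_2$ are supported on a set of measure $O(T^{(d+1)/2})$. In particular $\la f,u_2\ra=O_k(1)$.

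The resolvent identity gives
$$
\la R(z)f,h\ra=\la f,u_2\ra-\la Vu_1,u_2\ra+\la R(z)Vu_1,Vu_2\ra.
$$
The summands of $V$ with index greater than $j$ vanish on the supports of $u_1$ and $u_2$. Those with smaller index contribute $O_k((\log r)^d)$ to $\la Vu_1,u_2\ra$ and to $\|Vu_2\|_B$.

On the support of the $j$-th summand, $u_2=e^{ikx_1}$ and $u_1=J_k+o(r^{-(d-1)/2})$. The asymptotics of Bessel functions then give
$$
\re\la Vu_1,u_2\ra=c\,r^{(d-3)/2-\sigma}\Big(\int\beta(x/r)J_k^2\cos^2(kx_1)\,dx+o(r)\Big)\gtrsim c\,r^{(d-1)/2-\sigma}.
$$
On the other hand, $\|Vu_1\|_B\les c$ and $\|Vu_2\|_B\les c\,r^{(d-1)/2-\sigma}$ for large $r$. The implied constants in these last three bounds do not depend on $k$ or $c$.

If $c$ was chosen small enough, it follows that $|\la R(z)f,h\ra|\gtrsim r^{(d-1)/2-\sigma}$. Hence
$$
\|R(z)\|_{p\to p}\ge\frac{|\la R(z)f,h\ra|}{\|f\|_p\|h\|_{p'}}\gtrsim_k\frac{T^{(d-1)/4-\sigma/2}}{T^{-(d+1)/2+d/p}\ T^{-1+(d+1)/(2p')}}=T^{1+((d-1)\alpha-\sigma)/2}.
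$$
Lemma \ref{bump} gives $\delta\ge((d-1)\alpha-\sigma)/2$. The inequality $\delta\ge\delta(p)$ is part of Theorem \ref{thm:BR}.
\end{proof}

\subsection{Long-range potentials}\label{sec:long}
We show that the means contain the scattering matrix, which for $\mu<1$ is an oscillating multiplier of the type studied in \cite{Wai}.

\begin{proof}[Proof of Theorem \ref{thm:long}]
For $\mu\ge1$, apply Theorem \ref{thm:BR} with $V=V_L$. Now let $\mu<1$ and assume \eqref{unif}. Rescaling preserves the hypotheses, so we may take $\lambda_0=\frac14$. Fix $\epsilon>0$, put $T=r^{2+\epsilon}$, and let $r\to\infty$.

\smallskip
\emph{Step 1: the radial equation.} Let $\rho=|x|$ and $\nu=\ell+\frac{d-2}2$. On spherical harmonics of degree $\ell$, after conjugation by $\rho^{(d-1)/2}$, the operator $H$ becomes
$$
H^{(\nu)}=-\partial_\rho^2+(\nu^2-\tfrac14)\rho^{-2}+V.
$$
Let $y_{\nu,k}$ be its real regular solution at energy $k^2$, with asymptotic amplitude $1$. For $m$ supported in $(0,\infty)$, the spectral representation \cite{Wei} reads
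\begin{equation}\label{spec}
\la m(H^{(\nu)})f_1,f_2\ra=\frac2\pi\int_0^\infty m(k^2)\la f_1,y_{\nu,k}\ra\overline{\la f_2,y_{\nu,k}\ra}\,dk.
\end{equation}

Let $\nu\sim r$ and $|k-1|\le1/T$. With $\rho=\nu t$, the equation is $y''=(\nu^2Q-\frac1{4t^2})y$, where $Q=t^{-2}+V(\nu t)-k^2$. The function $Q$ has one zero, which is simple and close to $t=1$. Moreover $|t^j\partial_t^jV(\nu t)|\les\la\nu t\ra^{-\mu}$. Hence the error-control function of the turning point theorem \cite[Chapter 11, \S3]{Olv} has uniformly bounded variation on $(0,\infty)$. Up to a choice of sign, that theorem gives, uniformly for $\rho\sim T$,
$$
y_{\nu,k}(\rho)=\sin\phi_{\nu,k}(\rho)+o(1),\qquad\phi_{\nu,k}(\rho)=\frac\pi4+\int_{\rho_0}^\rho\big(k^2-Zt^{-\mu}-\nu^2t^{-2}\big)^{1/2}dt,
$$
where $\rho_0\sim\nu$ is the turning point.

Let $\Phi$ be a fixed primitive of $(1-Z\rho^{-\mu})^{1/2}$ for large $\rho$. Then $\phi_{\nu,1}(\rho)=\Phi(\rho)+\vartheta(\nu)+O(\nu^2/\rho)$, which defines $\vartheta$. Also $\partial_k\phi_{\nu,k}=\rho(1+o(1))$ for $\rho\sim T$. Thus
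\begin{equation}\label{wkb}
y_{\nu,k}(\rho)=\sin\big(\Phi(\rho)+(k-1)\rho+\vartheta(\nu)\big)+o(1).
\end{equation}

Differentiating in $\nu$ at $k=1$ and substituting $t=\rho_0/v$, we find
$$
\vartheta'(\nu)=-\int_0^1\big(1-v^2+\varepsilon(1-v^\mu)\big)^{-1/2}dv,\qquad\varepsilon=Z\rho_0^{2-\mu}\nu^{-2}.
$$
Here $\varepsilon$ is an analytic function of $Z\nu^{-\mu}$, with value $0$ and derivative $1$ at the origin. The integral is analytic in $\varepsilon$, equals $\pi/2$ at $\varepsilon=0$, and has nonzero derivative there. So $\vartheta_0(\nu)=\vartheta(\nu)+\frac\pi2\nu$ satisfies, for large $\nu$,
\begin{equation}\label{phase}
|\vartheta_0'|\sim\nu^{-\mu},\qquad|\vartheta_0''|\sim\nu^{-1-\mu},\qquad|\vartheta_0^{(j)}|\les\nu^{1-\mu-j}\quad(j\ge1).
\end{equation}

\smallskip
\emph{Step 2: angular profiles.} Let $\mathcal Z_\ell$ be the zonal reproducing kernel of degree $\ell$ on $S^{d-1}$. Fix a nonzero $\beta\ge0$ in $C_c^\infty(1,2)$ and put
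$$
b=\sum_\ell\beta(\nu/r)\mathcal Z_\ell,\qquad a=\sum_\ell\beta(\nu/r)e^{-2i\vartheta(\nu)}\mathcal Z_\ell.
$$
Then $\|a\|_2=\|b\|_2\sim r^{(d-1)/2}$. Also $\|b\|_1\les1$, since $b$ is the kernel of a smooth Littlewood--Paley cutoff. We claim that
\begin{equation}\label{flat}
\|a\|_\infty\les r^{(d-1)(1+\mu)/2}.
\end{equation}

Up to a constant of modulus one and the antipodal map, we may replace $\vartheta$ by $\vartheta_0$. At angular distance $\gamma\le\pi/2$ from the pole, the classical asymptotics of Gegenbauer polynomials give
$$
\mathcal Z_\ell=\sum_\pm e^{\pm i\nu\gamma}A_\pm(\nu,\gamma),\qquad|\partial_\nu^jA_\pm|\les\nu^{d-2-j}(1+\nu\gamma)^{-(d-2)/2}.
$$
On the other hemisphere, use $\mathcal Z_\ell(-\omega)=(-1)^\ell\mathcal Z_\ell(\omega)$. Now apply Poisson summation in $\ell$.

By \eqref{phase}, a stationary point occurs only when $\gamma\sim r^{-\mu}$, and then only in one of the resulting integrals. Van der Corput's lemma bounds that integral by a constant times
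$$r^{(1+\mu)/2}\,r^{d-2}\,r^{-(1-\mu)(d-2)/2}=r^{(d-1)(1+\mu)/2}.$$
In all the other integrals, each integration by parts gains a factor $O(r^{\mu-1})$, and their sum is $O(r^{-N})$. This proves \eqref{flat}. By interpolation,
\begin{equation}\label{ab}
\|a\|_p\|b\|_{p'}\les r^{-(1-\mu)(d-1)\alpha}\|b\|_2^2.
\end{equation}

\smallskip
\emph{Step 3: testing.} Put
$$
f=\rho^{-\frac{d-1}2}e^{-i\Phi(\rho)}\beta(\rho/T)\,a(\omega),\qquad h=\rho^{-\frac{d-1}2}e^{i\Phi(\rho)}\beta(\rho/T)\,b(\omega).
$$
Let $\check\beta(t)=\int e^{itv}\beta(v)\,dv$. Choose $\psi\in C_c^\infty(-1,1)$ with $\int\psi\check\beta^2\ne0$, and define $m(k^2)=\psi(T(k-1))$ for $k>0$, with $m=0$ on $(-\infty,0]$. By \eqref{wkb},
$$
\int_0^\infty e^{-i\Phi}\beta(\rho/T)\,y_{\nu,k}\,d\rho=\frac T{2i}\,e^{i\vartheta(\nu)}\check\beta(T(k-1))+o(T).
$$
The integral with $e^{i\Phi}$ in place of $e^{-i\Phi}$ is the complex conjugate of this one. So \eqref{spec} gives
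$$
\la m(H)f,h\ra=-\frac T{2\pi}\Big(\int\psi\check\beta^2+o(1)\Big)\|b\|_2^2.
$$
Since $\|f\|_p\|h\|_{p'}\sim T\|a\|_p\|b\|_{p'}$, Lemma \ref{bump} and \eqref{ab} yield
$$r^{(1-\mu)(d-1)\alpha}\les T^\delta=r^{(2+\epsilon)\delta}.$$
Let $r\to\infty$ and then $\epsilon\to0$. At $p=p_c$ the resulting lower bound is positive while $\delta(p_c)=0$, so the conjecture fails.
\end{proof}

\appendix
\section{Local energy decay for the Hamiltonian}\label{app}

We use three standard facts. In (i) and (ii), $s>\frac12$ and the operators are unscaled.
\begin{enumerate}
\item[(i)] Under Assumption \ref{assum} there are no positive eigenvalues \cite[Theorem XIII.58]{RS}. The operator $\la x\ra^{-s}R(z)\la x\ra^{-s}$ is uniformly bounded on $L^2$ for non-real $z$ with $\re z$ in a compact subset of $(0,\infty)$ \cite[Section 30.2]{Hor}.
\item[(ii)] For the smooth potential $V_L$ alone, the same norm is $O((\re z)^{-1/2})$ as $\re z\to\infty$ \cite{Jen}.
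\item[(iii)] If $\re z\in\Lambda$ and $B,B'$ are balls of radii $\rho,\rho'\ge1$ with arbitrary centers, then $\|1_BR_0(z)1_{B'}\|_{2\to2}\les(\rho\rho')^{1/2}$ \cite{AH}.
\end{enumerate}

\begin{proposition}\label{LE}
Let $H=H_k$, $s>\frac12$, $w=\sum_{j=0}^n\la x-Y_j\ra^{-s}$ and $u=R(\lambda+i/T)\chi(H)f$. Then, uniformly in $k\ge k_0$ and $T\ge2$,
$$
\int_\Lambda\big(\|wu\|_2^2+\|w\nabla u\|_2^2\big)\,d\lambda\les\|f\|_2^2.
$$
\end{proposition}
\begin{proof}
We may assume $2s\le1+\sigma$. Let $\re z\in\Lambda$ and $0<|\im z|\le1$. For any bounded weight $w_1$ with $|\nabla w_1|\les w_1$, integration by parts and Hardy's inequality give
\begin{equation}\label{ell}
\|w_1\nabla v\|_2\les\|w_1v\|_2+\|w_1(H-z)v\|_2.
\end{equation}
The same holds for $H_0+V_L$ in place of $H$. By \eqref{ell} and Kato's theory of locally smooth operators \cite[Theorem XIII.30]{RS}, it suffices to show that $\|wR(z)w\|_{2\to2}\les1$. For $k$ in a compact subset of $(0,\infty)$ this is (i), so let $k$ be large.

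Put $R_L=(H_0+V_L-z)^{-1}$ and $w_*=k^{-1/2}\la x/k\ra^{-s}$. By (ii) and scaling, $\|w_*R_Lw_*\|\les1$. By (iii) and dyadic summation, $\|w_1R_0w_2\|\les1$ for $w_1,w_2\in\{w,w_*\}$.

Let $\theta_k=\theta(x/Ck)$, with $C$ so large that $w(1-\theta_k)\les w_*$. Then
$$
\theta_kR_L=R_0\theta_k+R_0\big([H_0,\theta_k]-\theta_kV_L\big)R_L.
$$
The first order operator in parentheses has coefficients $O(w_*^2)$. With \eqref{ell}, this gives
$$\|wR_Lw_2\|\les1+\|w_*R_Lw_2\|\quad\text{for }w_2\in\{w,w_*\}.$$
Use this with $w_2=w_*$, take adjoints, and use it again with $w_2=w$. We obtain $\|wR_Lw\|\les1$.

Finally, \eqref{resc}, Hardy's inequality and $2s\le1+\sigma$ give
$$\|w^{-1}V_jv\|_2\les k^{-1/2}\big(\|wv\|_2+\|w\nabla v\|_2\big).$$
Hence $K=w^{-1}(V-V_L)R_Lw$ has norm $O(k^{-1/2})$. It follows that $wR(z)w=wR_Lw(I+K)^{-1}$ is uniformly bounded.
\end{proof}

\end{document}
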